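\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\RF}{\textsc{Random-Facet}}
\newcommand{\RP}{\textsc{Random-Facet}$^{1P}$}
\newcommand{\RB}{\textsc{Random-Bland}}
\newcommand{\GG}{\mathcal{G}}

\title{The subexponential bounds for \RF\ are tight\\ for linear programs and for shortest paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \RF\ pivoting rule of Kalai and of Matou\v{s}ek, Sharir and Welzl solves a linear program with $n$ equality constraints and $m=n+d$ non-negative variables in an expected number of $2^{O(\sqrt{n\log(2d/\sqrt n)})}$ pivoting steps, for $\sqrt n\le d\le 2^n$. Friedmann, Hansen and Zwick proved a lower bound of $2^{\tilde\Omega(\sqrt[3]{m})}$. We show that the upper bound is attained throughout this range, up to the constant in the exponent. In particular, the worst case over programs with $m$ inequalities is $2^{\Theta(\sqrt{m\log m})}$. For acyclic \emph{shortest paths} problems with $n$ vertices and $2n\le m\le 2^n$ edges we prove a lower bound of $2^{\Omega(\sqrt{n\log(m/n)})}$, which matches a recent upper bound of Zwick. For $m=2n$ the graphs have out-degree two. We also show that \RP, the one-permutation variant of the rule, requires \emph{exponential} expected time.
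\end{abstract}

\section{Introduction}

The simplex algorithm solves a linear program (LP) by walking along improving edges of its feasible region, guided by a \emph{pivoting rule}. No rule is known to guarantee a polynomial number of steps, and since the work of Klee and Minty \cite{KM} most deterministic rules have been shown to be exponential (see \cite{AZ}).

Kalai \cite{Kalai} and Matou\v{s}ek, Sharir and Welzl \cite{MSW} discovered that the randomized rule \RF\ is subexponential. On an LP with $n$ equality constraints and $m=n+d$ non-negative variables, where $\sqrt n\le d\le 2^n$, its expected number of pivoting steps is at most
\begin{equation}\label{eq:ub}
2^{O\left(\sqrt{n\log(2d/\sqrt n)}\right)}.
\end{equation}
(For this form of the bound, see \cite{HZ15}.) More is known for acyclic unique sink orientations (AUSOs) of products of simplices, a class that includes acyclic shortest paths problems with generic costs. For $n$ vertices of out-degree two, G\"artner \cite{Gartner} gave the bound $e^{2\sqrt n}$. For $n$ vertices and $2n\le m\le 2^n$ edges, Zwick \cite{Zwick} recently gave the bound
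\begin{equation}\label{eq:zwick}
2^{O\left(\sqrt{n\log(m/n)}\right)}.
\end{equation}
Modified algorithms with better guarantees appear in \cite{HZ15,HZ26}.

Matou\v{s}ek \cite{Matousek} found abstract optimization problems on which \RF\ comes close to its upper bound, but G\"artner \cite{Gartner} showed that the actual LPs in Matou\v{s}ek's class of cubes are solved in polynomial time. Superpolynomial lower bounds for actual LPs are due to Friedmann, Hansen and Zwick \cite{FHZ11,Hansen,FHZ}. The best one known to us is $2^{\tilde\Omega(\sqrt[3]m)}$, proved in \cite{FHZ} for acyclic shortest paths. The same paper proves $2^{\tilde\Omega(\sqrt m)}$ bounds for two variants, \RP\ and \RB. It asks whether the cube root can be replaced by a square root, whether graphs of out-degree two suffice, and whether the two variants are subexponential.

In this paper we prove that \eqref{eq:ub} and \eqref{eq:zwick} are both tight, up to the constant in the exponent, for all the parameters indicated. The lower bound matching \eqref{eq:zwick} (Theorem~\ref{thm:graph}) answers the first two questions. It gives $2^{\Omega(\sqrt m)}$ on graphs of out-degree two, and hence explicit AUSOs of the cube, realized by LPs, on which G\"artner's bound has the right order in the exponent.

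General LPs turn out to be harder still. The lower bound matching \eqref{eq:ub} (Theorem~\ref{thm:lp}) gives $2^{\Omega(\sqrt{m\log m})}$ for $n=d$. The rule of Hansen and Zwick \cite{HZ15} needs only $2^{O(\sqrt m)}$ steps in this case, so it really is faster than \RF\ in the worst case. For $d=\lceil\sqrt n\,\rceil$ we get $d$-dimensional polytopes with $O(d^2)$ facets on which \RF\ takes $2^{\Omega(d)}$ steps.

We answer the third question for \RP, whose worst-case expected number of steps is $2^{\Theta(m)}$ (Theorem~\ref{thm:perm}). Simulations in \cite{Matousek} had already suggested that one-permutation variants can be much slower than the original. For \RB\ we only show that acyclic graphs cannot give more than $e^{2\sqrt m}$ (Theorem~\ref{thm:bland}).

Sections~\ref{sec:alg} and~\ref{sec:sp} recall the algorithms and the shortest paths LP. Section~\ref{sec:high} explains the approach and sets up the counting argument common to our lower bounds. Section~\ref{sec:constr} constructs the graphs. Sections~\ref{sec:graph} and~\ref{sec:lp} prove the two lower bounds for \RF. Sections~\ref{sec:perm} and~\ref{sec:bland} treat the variants, and Section~\ref{sec:concl} lists what remains open.

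\section{\RF\ and its variants}\label{sec:alg}

Consider a non-degenerate LP with a finite optimum,
\[
\min\ c^Tx\quad\text{subject to}\quad Ax=b,\ x\ge0,
\]
where $A\in\mathbb R^{n\times m}$ has rank $n$. Let $E$ be its set of variables. A variable $e$ is \emph{improving} for a feasible basis $B$ if its reduced cost is negative, and $B[e]$ is then the basis obtained by pivoting $e$ in. A feasible basis $B\subseteq F\subseteq E$ is \emph{optimal for $F$} if no variable of $F$ is improving. We write $F-e$ and $F+e$ for $F\setminus\{e\}$ and $F\cup\{e\}$.

The call $\RF(F,B)$ returns a basis that is optimal for $F$, as follows.
\begin{enumerate}
\item If $F=B$, return $B$. Otherwise \emph{pick} $e\in F\setminus B$ uniformly at random.
\item Compute $B'=\RF(F-e,B)$. This is the \emph{left call}.
\item If $e$ is not improving for $B'$, return $B'$. Otherwise pivot and return $\RF(F,B'[e])$. This is the \emph{right call}.
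\end{enumerate}
The initial call is $(E,B_0)$. The calls form a finite binary tree, whose right calls are in bijection with the pivoting steps.

Both variants draw a single uniformly random permutation $\sigma$ of $E$ in advance. \RP\ picks the $\sigma$-first variable of $F\setminus B$. \RB\ picks the $\sigma$-first variable of $F$, basic or not, and returns $B$ when $F=\emptyset$. It need not maintain $B\subseteq F$, but no variable of $F$ is improving for the basis it returns. It is equivalent to Bland's rule with a random order of the variables \cite{FHZ}.

Our instances have ties among their costs. The proofs apply to whichever optimal bases are returned and count only strictly improving steps, so they remain valid after a sufficiently small generic perturbation of the costs.

\section{Shortest paths}\label{sec:sp}

Take an acyclic directed graph with edge costs $c$, in which all vertices can reach a target $\mathsf t$. Let it have $m$ edges and $n$ vertices other than $\mathsf t$. Sending one unit of flow from every vertex to $\mathsf t$ at minimum cost is a non-degenerate LP with one variable per edge and one equation per non-target vertex.

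The feasible bases of this LP are the \emph{trees}, obtained by choosing one outgoing edge at each non-target vertex. Let $y_B(v)$ be the length of the path from $v$ to $\mathsf t$ in the tree $B$. An edge $(v,v')$ is improving if $c(v,v')+y_B(v')<y_B(v)$, and pivoting it in replaces the tree edge that leaves $v$. A tree is optimal for $F$ exactly when it is a shortest paths tree of the subgraph $F$. If all out-degrees are two, the feasible region is a combinatorial cube.

\section{A high-level description of the proofs}\label{sec:high}

Follow one branch of the recursion, and imagine that every non-basic variable is picked at rate $1$. The graphs of \cite{FHZ} simulate a counter with $N$ bits. A relevant branch sets about $\sqrt N$ bits, and each time it waits for a pick on one particular path of length $s$. This must be over before the rest of the graph has been removed, which forces $s\approx\sqrt N$ and a size of about $N^{3/2}$.

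We do not simulate a counter. Our instances have $k$ levels of size $O(s)$, and each level multiplies the expected number of branches by a constant larger than $1$. The important variables of a level stay in the basis, where they cannot be picked, until the branch reaches that level. The level is then passed in time about $1/s$. If the rest of the instance survives until time $T$, we can take $s\approx k/T$. This gives $n\approx k^2/T$ and a lower bound of $2^{\Omega(\sqrt{nT})}$.

A variable with $D$ copies survives until time about $\log D$. In a graph every vertex needs copies of its own, so $D\approx m/n$. In a general LP we let all levels share their copies, which allows $D$ to be roughly $d/\sqrt n$. This accounts for the difference between \eqref{eq:ub} and \eqref{eq:zwick}.

From \cite{FHZ} we take parallel copies of edges, paths with increasingly expensive exits, and levels that communicate through two vertices on geometrically decreasing scales. Counting steps through branches of the recursion tree is due to G\"artner \cite{Gartner} and is also used in \cite{FHZ}. The levels of our LP are coupled in the spirit of deformed products \cite{KM,AZ}.

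\subsubsection*{Levels and types.}
Every variable is either \emph{fast} or \emph{slow}. Slow variables come in \emph{bundles} of $D$ copies with the same column and cost. Fast variables are divided into \emph{levels}, and each level consists of three \emph{groups} of size $s$, numbered $1,2,3$.

A group is \emph{broken} in $F$ if it is not contained in $F$. The \emph{type} of a level is the set of its broken groups. Each construction declares every type either \emph{quiet} or \emph{loud}, in such a way that
\[
\emptyset,\quad\{1\},\quad\{1,2\},\quad\{1,2,3\}\qquad\text{are}\qquad\text{quiet,\quad loud,\quad quiet,\quad loud.}
\]
A variable $e\in F$ is \emph{critical for level $i$} if that level is quiet in $F$ and loud in $F-e$.

The constructions are designed so that a left call in which level $i$ is loud drives the fast variables of level $i+1$ out of the basis. The right call that follows a critical pick therefore starts with level $i+1$ exposed. If the groups of a level are hit in the order $1,2,3$, there are two critical picks, and the branch splits.

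\begin{definition}[Descents]
Let $\omega\in\{1,2\}^k$. The \emph{$\omega$-descent} starts at the initial call, in phase $1$. In phase $i$ it moves to the right call in two cases:
\begin{itemize}
\item the pick is the $\omega_i$-th one in this phase that is critical for level $i$, and this move \emph{completes} the phase;
\item the pick is critical for level $i-1$.
\end{itemize}
In all other cases it moves to the left call. The descent \emph{succeeds} if all the calls it requires exist and it completes phase $k$.
\end{definition}

\begin{lemma}\label{lem:count}
In every run of \RF\ or \RP, the number of pivoting steps is at least the number of successful descents.
\end{lemma}
\begin{proof}
A successful descent ends at a right call. Suppose that two words first differ in position $i$. Their descents agree until the first pick of phase $i$ that is critical for level $i$. There one moves right and the other left, so they end at different calls.
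\end{proof}

\subsubsection*{Clocks.}
For \RF\ and a fixed $\omega$, we generate the descent in continuous time. Every variable gets an independent Poisson clock of rate $1$. At a call $(F,B)$, the pick is the next variable of $F\setminus B$ whose clock rings. When the descent moves right, the left call that it skips is executed instantly, using separate random bits. As the clocks are memoryless, each pick is uniform given the past, so the descent has the correct distribution.

Fix a time horizon $T$. A bundle is \emph{safe} if one of its copies does not ring in $[0,T]$. Bundles are unsafe independently, each with probability
\[
\theta=(1-e^{-T})^D\le\exp(-De^{-T}).
\]
For every pick $e$ made by time $T$, the set $F-e$ meets all safe bundles. Conditioned on the slow clocks, the fast clocks are still independent Poisson processes.

Each construction will specify when a call is \emph{ready} for phase $i$.

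\begin{lemma}\label{lem:branch}
Let $\GG$ be an event determined by the slow clocks, and let $p_1,p_2\ge0$. Suppose that the following hold for every $\omega$ and every outcome of the slow clocks in $\GG$.
\begin{enumerate}
\item[(i)] The initial call is ready for phase $1$.
\item[(ii)] If phase $i$ starts by time $(i-1)T/k$ at a call that is ready for it, then with probability at least $p_{\omega_i}$, given the past, it is completed within time $T/k$ at a call that is ready for phase $i+1$.
\end{enumerate}
Then the expected number of pivoting steps of \RF\ is at least $\Pr[\GG]\,(p_1+p_2)^k$.
\end{lemma}
\begin{proof}
The $\omega$-descent succeeds with probability at least $\Pr[\GG]\prod_i p_{\omega_i}$. Sum over $\omega$ and apply Lemma~\ref{lem:count}.
\end{proof}

\section{The lower bound graphs}\label{sec:constr}

The graph $G_{k,s,D}$ has levels $1,\dots,k$ and target $\mathsf t=u_0=w_0$. Level $i$ has vertices $u_i$, $w_i$ and $v_{i,h,j}$, for $h\in[3]$ and $j\in[s]$. Put $v_{i,h,s+1}=w_{i-1}$ and $\lambda_i=4^{k-i}s$. The edges are listed below. Each slow edge stands for a bundle of $D$ parallel copies.
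\[
\renewcommand{\arraystretch}{1.15}
\begin{array}{|l|c|l|}
\hline
\text{Edge}&\text{Cost}&\text{Role}\\ \hline
v_{i,h,j}\to v_{i,h,j+1}&0&\text{fast, in group $h$ of level $i$}\\
v_{i,h,j}\to u_{i-1}&2\lambda_i+j-1&\text{slow, called an \emph{exit}}\\
w_i\to v_{i,1,1}&0&\text{slow}\\
w_i\to v_{i,3,1}&\lambda_i&\text{slow}\\
u_i\to v_{i,2,1}&0&\text{slow}\\
u_i\to w_{i-1}&\lambda_i&\text{slow}\\ \hline
\end{array}
\]
The graph is acyclic, has $k(3s+2)$ non-target vertices, and has out-degrees at most $2D$. Each group is a path, which we call a \emph{chain}. The loud types are $\{1\}$, $\{1,3\}$ and $\{1,2,3\}$. The initial tree $B_0$ uses exits throughout level $1$, all fast edges of the other levels, and arbitrary edges at the vertices $u_i$ and $w_i$.

Seven bundles of each level are \emph{essential}: the four that leave $u_i$ and $w_i$, and the exits of the three vertices $v_{i,h,1}$. A set $F$ is \emph{functional} if it contains a tree and meets every essential bundle.

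\begin{lemma}\label{lem:level}
Let $F$ be functional, let $y$ denote distances to $\mathsf t$ in $F$, and put $g_i=y(w_i)-y(u_i)$. Let $B$ be optimal for $F$.
\begin{enumerate}
\item[(i)] Suppose $g_{i-1}\le0$. Then $B$ contains every unbroken chain of level $i$. If $e$ is the only edge of a chain of level $i$ that is missing from $F$, then $e$ is improving for $B$. Moreover, $g_i\ge\lambda_i$ if level $i$ is loud, and $g_i\le0$ if it is quiet.
\item[(ii)] Suppose $g_{i-1}\ge4\lambda_i$. Then $B$ uses an exit at every vertex $v_{i,h,j}$ that has an exit in $F$, and $g_i=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Shift all distances so that $y(w_{i-1})=0$. From a chain vertex, the route along the chain to $w_{i-1}$ has length $0$. A route through an exit has length at least $\rho=2\lambda_i-g_{i-1}\ge2\lambda_i$. This proves the first claim. It also proves the second, as the head of $e$ has distance $0$ and its tail has distance at least $\rho$.

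The first vertex of a chain has distance $0$ if the chain is unbroken, and exactly $\rho$ otherwise. Hence
\[
y(w_i)=\begin{cases}0&\text{if chain 1 is unbroken,}\\ \lambda_i&\text{if chain 1 is broken and chain 3 is not,}\\ \rho&\text{if chains 1 and 3 are broken,}\end{cases}
\qquad
y(u_i)=\begin{cases}0&\text{if chain 2 is unbroken,}\\ \lambda_i&\text{otherwise.}\end{cases}
\]
For the three loud types, $g_i$ equals $\lambda_i$, $\rho$ and $\rho-\lambda_i$. For type $\{1,2\}$ it equals $0$. For the remaining types, $y(w_i)=0\le y(u_i)$.

(ii) Shift so that $y(u_{i-1})=0$ and $y(w_{i-1})\ge4\lambda_i$. Exit costs are less than $3\lambda_i$ and increase strictly along a chain, so taking an available exit is strictly better than continuing. The three vertices $v_{i,h,1}$ therefore have distance $2\lambda_i$, and so do $u_i$ and $w_i$.
\end{proof}

\begin{lemma}\label{lem:trees}
Let $F$ be functional. Suppose that level $i$ is loud and that all levels other than $i$ and $i+1$ are quiet. Let $B$ be optimal for $F$. Then $B$ contains every unbroken chain outside level $i+1$, and it contains no fast edge of level $i+1$ whose tail has an exit in $F$. If $e$ is the only missing edge of a chain of level $i$, then $e$ is improving for $B$.
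\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:level} level by level, starting from $g_0=0$. We get $g_j\le0$ for $j<i$, then $g_i\ge\lambda_i=4\lambda_{i+1}$, then $g_{i+1}=0$, and finally $g_j\le0$ for $j>i+1$. So case (ii) applies to level $i+1$, and case (i) to all other levels.
\end{proof}

\section{Lower bound for \RF\ on shortest paths}\label{sec:graph}

\begin{theorem}\label{thm:graph}
Let $n$ be sufficiently large and let $2n\le m\le2^n$. There is an acyclic graph with at most $n$ vertices, out-degrees at most $m/n$ and non-negative integer costs, together with an initial tree, on which \RF\ performs an expected number of $2^{\Omega(\sqrt{n\log(m/n)})}$ pivoting steps. If $m\le n^2$, the graph may be taken to have no parallel edges.
\end{theorem}

The theorem follows from the next lemma by a choice of parameters.

\begin{lemma}\label{lem:graphmain}
If $\theta\le10^{-3}$ and $s\ge12k/T$, then \RF\ performs an expected number of at least $1.01^k$ pivoting steps on $G_{k,s,D}$, starting from $B_0$.
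\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
Take
\[
D=\lfloor m/(2n)\rfloor,\qquad T=10^{-4}\ln(2D),\qquad k=\lfloor\sqrt{nT}/12\rfloor,\qquad s=\lceil12k/T\rceil.
\]
If $D\le100$, then $\theta\le T<10^{-3}$. Otherwise $\theta\le\exp(-\sqrt{D/2})<10^{-3}$. Since $T\le10^{-4}n$, the number of vertices is at most $36k^2/T+5k+1\le n/2$. As $k=\Omega(\sqrt{n\log(m/n)})$, Lemma~\ref{lem:graphmain} gives the bound.

If $m\le n^2$, replace $D$ by $\min\{D,\lfloor n^{1/3}\rfloor\}$, which changes $T$ by at most a constant factor. At most $5k$ vertices are heads of slow edges. For each such vertex $x$, add $D$ new vertices with a single edge of cost $0$ to $x$, and send the $D$ copies in each bundle into $x$ to these $D$ vertices instead. The new edges belong to every tree, so the algorithm behaves as before. Only $5kD=o(n)$ vertices are added.
\end{proof}

We turn to Lemma~\ref{lem:graphmain}. Call a fast edge \emph{good} if the exit bundle at its tail is safe. Let $\GG$ be the event that all essential bundles are safe and that at least half of the edges of every chain are good. By Markov's inequality, a given chain violates this with probability at most $2\theta$. The levels are independent, so
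\begin{equation}\label{eq:G}
\Pr[\GG]\ge(1-7\theta-3\cdot2\theta)^k=(1-13\theta)^k.
\end{equation}

\begin{definition}[Valid calls]
A call $(F,B)$ is \emph{valid} for phase $i$ if:
\begin{enumerate}
\item[(a)] the levels with index less than $i$ are quiet, and those with index greater than $i$ have no broken chain;
\item[(b)] every fast edge of $F\setminus B$ outside level $i$ lies on a broken chain or is critical for level $i-1$;
\item[(c)] $B$ contains no good edge of level $i$.
\end{enumerate}
It is \emph{ready} for phase $i$ if, in addition, level $i$ has no broken chain.
\end{definition}

The initial call is ready for phase $1$. The next lemma is deterministic and does not depend on how picks are made.

\begin{lemma}\label{lem:valid}
Assume that all essential bundles are safe. Let a descent in phase $i$ be at a valid call $(F,B)$ with pick $e$, and suppose that $F-e$ meets all safe bundles. Then the call to which the descent should move exists. It is ready for phase $i+1$ if the move completes the phase, and valid for phase $i$ otherwise.
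\end{lemma}
\begin{proof}
Suppose that the move is to the left. By (b), the edge $e$ is slow, belongs to level $i$, or lies on a broken chain. Thus no type outside level $i$ changes. Neither does $B$, so (a)--(c) are preserved.

Suppose that the move is to the right. Then $e$ is critical for a level $\ell\in\{i-1,i\}$, so it lies on a chain $C$ that is unbroken in $F$. By (a), Lemma~\ref{lem:trees} applies to $F-e$ with loud level $\ell$. Hence $e$ is improving for the tree $B'$ returned by the left call, and the right call exists.

By the same lemma, $B'$ contains no good edge of level $\ell+1$. Outside that level it contains all chains that are unbroken in $F$, except $C$. The pivot changes only the edge at the tail of $e$, and every edge of $C$ is critical for level $\ell$ in $F$. So $(F,B'[e])$ satisfies (b) and (c) for phase $\ell+1$. It also satisfies (a), because level $\ell$ is quiet in $F$. If $\ell=i$, then level $i+1$ has no broken chain, so the call is ready.
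\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:graphmain}]
Condition on slow clocks in $\GG$. Let phase $i$ start at a ready call at time $\tau\le(i-1)T/k$, and consider the window $(\tau,\tau+T/k]$. By Lemma~\ref{lem:valid}, the calls visited in this window are valid for as long as the phase lasts. None of them is a leaf, since $F$ meets both bundles leaving $u_1$. By (c), all good edges of an unbroken chain of level $i$ lie in $F\setminus B$, and such an edge is picked when it rings.

Call level $i$ \emph{live} if each of its chains has a good edge that rings in the window. This fails with probability at most $3e^{-sT/(2k)}\le3e^{-6}<0.0075$.

Call level $i$ \emph{ordered} if the first ring after $\tau$ on its three chains is that of a good edge of chain $1$, and the first ring after $\tau$ on chains $2$ and $3$ is that of a good edge of chain $2$. By memorylessness, this has probability at least $\frac16\cdot\frac14=\frac1{24}$.

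Suppose that $\omega_i=1$ and the level is live. If the phase were not completed in the window, all three chains would be broken by left moves. The type would pass from quiet to loud, so one of these picks would be critical and would have completed the phase. Hence we may take $p_1=0.992$.

Suppose that $\omega_i=2$ and the level is live and ordered. Left moves then take the type from $\emptyset$ to $\{1\}$ and then to $\{1,2\}$. The first pick on chain $3$ is the second critical one, and it completes the phase within the window. Hence we may take $p_2=0.034<\frac1{24}-0.0075$.

By Lemma~\ref{lem:branch} and \eqref{eq:G}, the expectation is at least $(0.987\cdot1.026)^k\ge1.01^k$.
\end{proof}

\section{Lower bound for \RF\ on general linear programs}\label{sec:lp}

\begin{theorem}\label{thm:lp}
Let $n$ be sufficiently large and let $\sqrt n\le d\le2^n$. There is a non-degenerate LP with $n$ equality constraints, $n+d$ non-negative variables and a bounded feasible region, together with an initial basis, on which \RF\ performs an expected number of $2^{\Omega(\sqrt{n\log(2d/\sqrt n)})}$ pivoting steps.
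\end{theorem}

\subsubsection*{The construction.}
There are levels $0,1,\dots,k+1$. The quiet types are now $\emptyset$ and $\{1,2\}$, and all other types are loud. Put
\[
H=100s^2,\qquad M=100(k+2)s^2H,\qquad\mu_i=M^{2i-1}.
\]
We first define a polytope by inequalities. Level $i$ has a \emph{ceiling} $q_i$ and, for each $h\in[3]$, a \emph{height} $\alpha_{i,h}$ and a \emph{position} $\beta_{i,h}$. All levels share a \emph{pool} of coordinates $\xi_{h,j}$, for $h\in[3]$ and $j\in[s]$. Altogether there are $N=7(k+2)+3s$ coordinates. Write
\[
\|\xi\|=\sum_{h,j}\xi_{h,j},\qquad
\nu_i=\max\{\alpha_{i,1}-\alpha_{i,2},\ \alpha_{i,2}-\alpha_{i,1},\ q_i-\alpha_{i,3}\}.
\]
The inequalities are
\begin{align}
&\alpha_{i,h}\ge2j\beta_{i,h}-j^2-\mu_i\xi_{h,j}\qquad(j\in[s]),\tag{F}\\
&\xi_{h,j}\ge0,\qquad\|\xi\|\le1,\tag{S1}\\
&\tfrac12\le\beta_{i,h}\le s+\tfrac12,\tag{S2}\\
&\alpha_{i,h}\le q_i\le H,\tag{S3}\\
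&q_i\le2H-3\nu_{i-1}\qquad(i\ge1).\tag{S4}
\end{align}
Each instance of (S4) stands for three linear inequalities. The objective is to maximize
\[
\Phi=\sum_{i=0}^{k+1}M^{-2i}\bigl(q_i+\alpha_{i,1}+\alpha_{i,2}+\alpha_{i,3}\bigr)-\|\xi\|.
\]

Here is the idea. When the pool is small, the inequalities (F) of a group describe a convex polygonal floor far below the ceiling $H$. Breaking the group pins its height to this floor. A loud level pushes the next ceiling below the floor. The pool must then move to make room, and this makes almost all inequalities (F) of the next level tight. The growth of $\mu_i$ ensures that earlier levels barely notice the movement.

The slacks of the inequalities determine the $N$ coordinates. Taking the slacks as variables therefore gives an LP in standard form, whose number of equations is the number of inequalities minus $N$. The slack $x_{i,h,j}$ of (F) is fast and belongs to group $h$ of level $i$. Every other slack is replaced by a sum of $D$ non-negative copies, which form a bundle. Call the resulting program $L_{k,s,D}$.

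It has at most $(3s+6)(k+2)$ equations. Its number $R$ of bundles satisfies $N\le R\le3s+13(k+2)$, and its number of variables exceeds its number of equations by $N+(D-1)R\le DR$. A basis contains at most one copy from each bundle. Hence, for each feasible basis, \emph{exactly $N$ inequalities have no basic slack variable, and all of them are tight.}

Let $B_0$ be a basis that is optimal for $E-x_{0,1,1}$. (The proof of Lemma~\ref{lem:bases} exhibits a feasible point with $x_{0,1,1}=0$.) To remove degeneracy, we run the algorithm with right-hand side $b+A_{B_0}(\varepsilon,\varepsilon^2,\dots)^T$ for a sufficiently small $\varepsilon>0$. This standard perturbation keeps $B_0$ feasible and does not change reduced costs. Every basis that is feasible after it is also feasible before it. So a basis returned by a call on $F$ is optimal for $F$ in the unperturbed program, and it suffices to describe such bases.

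\subsubsection*{Optimal bases when variables are removed.}
A set of fast variables is \emph{admissible} if it contains at most two variables of each group, with consecutive indices when there are two. Below, the non-basic variables include those outside $F$.

\begin{lemma}\label{lem:bases}
Suppose that $F$ meets every bundle and that the set $K$ of fast variables outside $F$ is admissible. Suppose that, for some $0\le p\le k$, the levels with index less than $p$ are quiet, level $p$ is loud, and the later levels have no broken group. Let $B$ be optimal for $F$. Then:
\begin{enumerate}
\item[(i)] the non-basic fast variables outside level $p+1$ form an admissible set and lie in broken groups;
\item[(ii)] all but at most three fast variables of level $p+1$ are non-basic;
\item[(iii)] if $e\in K$ and level $p$ is quiet in $F+e$, then $e$ is improving for $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
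The solution given by $B$ maximizes $\Phi$ over the face on which the slacks in $K$ vanish.

\medskip\noindent\textbf{Step 1: an upper bound on the face.}
For a broken group $(i,h)$, let $a=a_{i,h}$ be the least index with $x_{i,h,a}\in K$. At every point of the face,
\[
\beta_{i,h}\le a+\tfrac12+\tfrac12\mu_i\|\xi\|.
\]
This follows from $x_{i,h,a+1}-x_{i,h,a}\ge0$ if $a<s$, and from (S2) if $a=s$. Since $x_{i,h,a}=0$, we obtain
\begin{equation}\label{eq:height}
\alpha_{i,h}\le a(a+1)+s\mu_i\|\xi\|.
\end{equation}

Define the \emph{ideal value} of the height of a broken group to be $a(a+1)\in[2,2s^2]$. The ideal value of every other height, and of every ceiling, is $H$. Let $U(K)$ be the value of $\Phi$ at the ideal values and $\xi=0$.

Each height and each ceiling has an upper bound on the face, namely \eqref{eq:height} for broken groups and $H$ otherwise. Let $\delta_i\ge0$ be the total amount by which the ceiling and the three heights of level $i$ fall short of their upper bounds. We have $M^{-2i}\mu_i=1/M$, and there are at most $3(k+2)\le M/(2s)$ broken groups. So every point of the face satisfies
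\begin{equation}\label{eq:loss}
U(K)-\Phi\ \ge\ \tfrac12\|\xi\|+\sum_iM^{-2i}\delta_i .
\end{equation}

\medskip\noindent\textbf{Step 2: a nearly optimal point.}
Set all pool coordinates to $\xi^*=H/\mu_{p+1}=HM^{-2p-1}$. For a broken group, set $\beta_{i,h}=a+\frac12$ and $\alpha_{i,h}=a(a+1)-\mu_i\xi^*$. Set all other positions to $\frac12$. Set the ceiling and the heights of level $p+1$ to $-H$, and all remaining ceilings and heights to $H$.

In a broken group this gives $x_{i,h,j}=(j-a)(j-a-1)$. This is non-negative and vanishes for $j=a$ and $j=a+1$, so it vanishes on $K$. In level $p+1$ we get $x_{p+1,h,j}=j^2-j\ge0$, and the remaining inequalities (F) clearly hold.

For $i\le p$ we have $\mu_i\xi^*\le H/M^2\le1$, so the heights of broken groups lie in $[1,2s^2]$. Thus $\nu_i\le2s^2$ for $i<p$, $\nu_p\le H$, and $\nu_i=0$ for $i>p$. This gives (S4), and (S1)--(S3) are immediate. The point therefore lies on the face, and at this point
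\begin{equation}\label{eq:near}
U(K)-\Phi\ \le\ 3s\xi^*+3(k+2)\xi^*/M+8HM^{-2p-2}\ \le\ 4s\xi^*.
\end{equation}

To prove (iii), note that $e$ is the only member of $K$ in its group, and that all levels are quiet in $F+e$. Apply the same recipe to $K-e$, but with $\xi=0$ and with level $p+1$ also set to $H$. This gives a point that is feasible for $F+e$ and has value $U(K-e)>U(K)$. By \eqref{eq:loss}, this exceeds the value of $B$. As no variable of $F$ is improving, $e$ must be.

\medskip\noindent\textbf{Step 3: the approximate location of the optimum.}
From now on consider the point given by $B$. By \eqref{eq:loss} and \eqref{eq:near}, $\|\xi\|\le8s\xi^*<1$, and for all $i\le p$,
\begin{equation}\label{eq:small}
\delta_i\le4sH/M\le\tfrac12,\qquad s\mu_i\|\xi\|\le8s^2H/M^2\le\tfrac12.
\end{equation}
So in levels $i\le p$ all ceilings and heights are within $\frac12$ of their ideal values. The heights of broken groups lie in $[0,H/20]$, and the other heights and the ceilings lie in $[H-\frac12,H]$.

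It follows that $\nu_i\le H/20$ for the quiet levels $i<p$. In the loud level $p$, either group $3$ is broken or exactly one of groups $1$ and $2$ is. Hence $\nu_p\ge0.9H$, and (S4) gives $q_{p+1}\le-0.7H$. By (F) and (S3),
\[
\mu_{p+1}\xi_{h,j}\ge0.7H-s^2>0\qquad\text{for all $h$ and $j$.}
\]
Thus no inequality (S1) is tight.

Now raise the heights of level $p+1$ to $q_{p+1}$, and raise all ceilings and heights of later levels to $H$. This makes $\nu_i=0$ for $i>p$, and it stays on the face because these levels have no broken group. By optimality it changes nothing. So these coordinates already have the stated values.

\medskip\noindent\textbf{Step 4: counting tight inequalities.}
Let $i\ne p+1$. If $i\ge1$, then $\nu_{i-1}\le H/20$, so none of the inequalities (S4) for $q_i$ is tight.

In an unbroken group of level $i$ we have $\alpha_{i,h}\ge H-\frac12>\beta_{i,h}^2\ge2j\beta_{i,h}-j^2$, so no inequality (F) is tight. Only $\alpha_{i,h}\le q_i$ and one inequality (S2) can be tight.

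In a broken group, $\alpha_{i,h}\le q_i$ is not tight. Write
\[
x_{i,h,j}=(j-\beta_{i,h})^2+\mu_i\xi_{h,j}+\alpha_{i,h}-\beta_{i,h}^2,
\]
and let $j_0\in[s]$ be within $\frac12$ of $\beta_{i,h}$. If $x_{i,h,j}=0$, then $x_{i,h,j}\le x_{i,h,j_0}$, and \eqref{eq:small} gives $(j-\beta_{i,h})^2\le\frac14+\frac12<1$. At most two indices $j\in[s]$ satisfy this, and they are consecutive. Only one does if an inequality (S2) is tight. Since non-basic fast variables vanish, (i) follows.

We have shown that each group outside level $p+1$ accounts for at most two tight inequalities. Including $q_i\le H$, each level $i\ne p+1$ accounts for at most seven. In level $p+1$, at most ten inequalities other than (F) are tight: four upper bounds on the ceiling and two inequalities per group. Exactly $N$ inequalities have no basic slack, and all of them are tight. At least
\[
N-7(k+1)-10=3s-3
\]
of them are therefore inequalities (F) of level $p+1$. This proves (ii).
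\end{proof}

\subsubsection*{The behavior of the algorithm.}

\begin{lemma}\label{lem:lpmain}
Let $T\ge1$, $D=\lceil20e^T\rceil$ and $s=\lceil1000\max\{1,k/T\}\rceil$. Then \RF\ performs an expected number of at least $1.03^k$ pivoting steps on $L_{k,s,D}$, starting from $B_0$.
\end{lemma}
\begin{proof}
Let $\GG$ be the event that all bundles are safe. We have $s\le1000k$, so $R\le3039k$. Since $\theta\le e^{-20}$, we get $\Pr[\GG]\ge(1-10^{-5})^k$.

Call $(F,B)$ \emph{ready} for phase $i$ if:
\begin{enumerate}
\item[(a)] the levels with index less than $i$ are quiet, and the other levels have no broken group;
\item[(b)] all but at most three fast variables of level $i$ are non-basic;
\item[(c)] apart from at most two \emph{stray} variables in $F\setminus B$, the non-basic fast variables outside level $i$ form an admissible set and lie in broken groups.
\end{enumerate}
By Lemma~\ref{lem:bases} with $p=0$, the call $(E,B_0)$ is ready for phase $1$. Its strays are the non-basic variables of group $1$ of level $0$.

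Condition on slow clocks in $\GG$, and let phase $i$ start at a ready call by time $(i-1)T/k$. Call a variable \emph{relevant} if, at this moment, it is a stray or a non-basic fast variable of level $i$. The basis does not change until the descent moves right. Until then, a pick that is not relevant changes no type, leads to a left move, and by (c) keeps the set of removed fast variables admissible.

The rings of relevant variables form a Poisson process of rate between $3s-3$ and $3s+2$. By Markov's inequality, the first three of them occur within time $T/k$, except with probability at most $k/((s-1)T)\le1/999$.

For $\omega_i=1$ we require that the first relevant ring belongs to level $i$. This pick is critical, since every type of size one is loud. For $\omega_i=2$ we require that the first three relevant rings belong to groups $1,2,3$ of level $i$, in this order. The first and third of these picks are then critical. Including the time limit, the two requirements are met with probabilities at least
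\[
1-\frac2{3s-1}-\frac1{999}\ge0.998=:p_1
\qquad\text{and}\qquad
\Bigl(\frac{s-3}{3s+2}\Bigr)^3-\frac1{999}\ge0.035=:p_2.
\]

In either case, let $e$ be the $\omega_i$-th critical pick, and let $F$ be the set of the call in which it is made. Lemma~\ref{lem:bases} applies to $F-e$ with $p=i$. By part (iii), $e$ is improving for the basis $B'$ returned by the left call, so the phase is completed.

The new basis is $B'+e-e'$ for some $e'\in B'$. Condition (a) for phase $i+1$ holds because level $i$ is quiet in $F$. Condition (b) follows from part (ii). Condition (c) follows from part (i), with two possible strays: the variable $e'$, and a second non-basic variable in the group of $e$. So the right call is ready for phase $i+1$.

Lemma~\ref{lem:branch} now gives the bound $((1-10^{-5})\cdot1.033)^k\ge1.03^k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lp}]
Put
\[
T=\max\{1,\tfrac12\ln(d/\sqrt n)\}\le n,\qquad\gamma=10^{-6},\qquad k=\lfloor\gamma\sqrt{nT}\rfloor,
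\]
and choose $D$ and $s$ as in Lemma~\ref{lem:lpmain}. The number of equations is at most
\[
12sk\le12000(k+k^2/T)\le12000(\gamma+\gamma^2)n\le n.
\]
Using $e^T\sqrt T\le e^{2T}\le e^2d/\sqrt n$, the number of variables exceeds the number of equations by at most
\[
DR\le21e^T\cdot3039\gamma\sqrt{nT}\le d.
\]
To reach $n$ and $d$ exactly, add equations $x'=1$ in new variables, and add further copies to one bundle. The new variables $x'$ are always basic, and extra copies only make a bundle more likely to be safe. As $k=\Omega(\sqrt{n\log(2d/\sqrt n)})$, the theorem follows from Lemma~\ref{lem:lpmain}.
\end{proof}

\section{Lower bound for \RP}\label{sec:perm}

With a single permutation, a variable that comes early in $\sigma$ and leaves the basis is picked before every late variable, however deep the recursion is. The levels therefore no longer have to share the time $T$, and chains of constant length suffice.

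\begin{theorem}\label{thm:perm}
For infinitely many $m$ there is an acyclic graph with $m$ edges and out-degree two, together with an initial tree, on which \RP\ performs an expected number of $2^{\Omega(m)}$ pivoting steps. There are also acyclic graphs with $m$ edges on which it performs $2^{\Omega(m/\log^2m)}$ steps with probability $1-o(1)$.
\end{theorem}

The first bound is tight, since there are at most $2^m$ bases.

\begin{proof}
We use $G_{k,s,D}$ and $B_0$. Generate $\sigma$ by giving the edges independent exponential \emph{labels} of mean $1$ and sorting them in increasing order. Call a bundle safe if one of its copies has a label larger than $T$. Define good edges and $\GG$ as in Section~\ref{sec:graph}. Then \eqref{eq:G} still holds.

Call a level \emph{live} if each of its chains has a good edge with label at most $T$. Call it \emph{ordered} if the least label on its three chains is on a good edge of chain $1$, and the least label on chains $2$ and $3$ is on a good edge of chain $2$. Given slow labels in $\GG$, the levels are independent. Each one is live with probability at least $1-3e^{-sT/2}$ and ordered with probability at least $1/24$.

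Suppose that $\GG$ holds and that all levels are live. We claim that the $\omega$-descent succeeds whenever all levels $i$ with $\omega_i=2$ are ordered.

Consider a valid call in phase $i$ at which some chain of level $i$ is unbroken. The good edges of that chain lie in $F\setminus B$, so there is a pick and its label is at most $T$. As long as this is the case, no safe bundle is exhausted, and Lemma~\ref{lem:valid} applies.

It remains to check that some chain of level $i$ stays unbroken throughout the phase. If $\omega_i=1$, the level stays quiet, so its type is never $\{1,2,3\}$. If $\omega_i=2$, the level is ordered, so chain $1$ is broken first and chain $2$ second. The first pick on chain $3$ then completes the phase. Thus the descent never gets stuck. The recursion tree is finite, so every phase is completed, and the claim follows.

By Lemma~\ref{lem:count}, the number of pivoting steps is then at least $2^J$, where $J$ is the number of ordered levels. Taking expectations level by level gives the lower bound
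\[
(1-13\theta)^k\bigl(1+\tfrac1{24}-6e^{-sT/2}\bigr)^k.
\]
For $D=1$, $T=10^{-3}$ and $s=12000$, this is at least $1.01^k$, and $m=O(k)$.

For the second statement take $T=1$ and $D=s=\lceil10\ln k\rceil$, so that $m=O(k\log^2k)$ and $\theta\le k^{-4}$. With probability $1-O(k^{-3})$, the event $\GG$ holds and all levels are live. By Chebyshev's inequality, $J\ge k/25$ with probability $1-o(1)$.
\end{proof}

\section{Upper bound for \RB\ on acyclic graphs}\label{sec:bland}

The analogue of Theorem~\ref{thm:perm} for \RB\ is false. The following argument counts increasing subsequences, as in \cite{Gartner,FHZ}. It shows that the $2^{\tilde\Omega(\sqrt m)}$ bound of \cite{FHZ} is optimal for acyclic graphs, up to logarithmic factors in the exponent.

\begin{theorem}\label{thm:bland}
On every acyclic graph with $m$ edges, and from every initial tree, \RB\ performs an expected number of at most $e^{2\sqrt m}$ pivoting steps.
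\end{theorem}
\begin{proof}
Order the vertices so that every edge leads to an earlier vertex, and fix an order of the edges that agrees with the order of their tails.

Consider a right call $(F,B'[e])$, where $e$ leaves the vertex $v$. At its start, no edge of $F$ leaving $v$ or an earlier vertex is improving. Pivots at later vertices do not change the distances of these vertices, so this remains true throughout the call. Hence every edge pivoted in during the call comes after $e$, both in the fixed order and in $\sigma$.

Along a path from the initial call, edges are picked in the order $\sigma$, with one repetition after each right turn. So a right call is determined by the sequence of edges at which its path turns right. This sequence is increasing in both orders. The expected number of such sequences is
\[
\sum_{j\ge1}\binom mj\frac1{j!}\le\Bigl(\sum_{j\ge0}\frac{m^{j/2}}{j!}\Bigr)^2=e^{2\sqrt m}.\qedhere
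\]
\end{proof}

\section{Concluding remarks and open problems}\label{sec:concl}

The worst-case expected number of steps of \RF\ is $2^{\Theta(\sqrt{n\log(2d/\sqrt n)})}$ on LPs with $\sqrt n\le d\le2^n$. On acyclic shortest paths problems with $2n\le m\le2^n$ it is $2^{\Theta(\sqrt{n\log(m/n)})}$. We have not determined the constants in the exponents, and those in our lower bounds are very small. In particular, we do not know whether an LP over a cube can force $e^{(2-o(1))\sqrt n}$ steps. Nor do we know the worst case when $d=o(\sqrt n)$.

The complexity of \RB\ on general LPs remains open. By Theorem~\ref{thm:bland}, an exponential lower bound would need instances other than acyclic graphs. It is also open whether the bounds for the modified rule of \cite{HZ15} are attained by actual LPs.

\end{document}
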